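\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}

\numberwithin{equation}{section}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Nearly Optimal Distributed Algorithms \\ for SDD Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized distributed algorithm that solves a symmetric diagonally dominant linear system to accuracy $\epsilon$ with $\mathrm{polylog}(n)\log(1/\epsilon)$ rounds of summation over disjoint connected parts of the network. In the CONGEST model it takes $\Ot((\sqrt n+D)\log(1/\epsilon))$ rounds on any network of diameter $D$, and $\Ot(D\log(1/\epsilon))$ rounds on planar and minor-free networks. For polynomially small $\epsilon$ these bounds are optimal up to polylogarithmic factors; earlier solvers lose a factor $n^{o(1)}$. More generally, on every network, solving such systems and summing over parts have the same round complexity up to polylogarithmic factors. The solver is a multigrid cycle whose coarse graphs are minors of the input. We construct it without recursion, by running the unfinished cycle backwards.
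\end{abstract}

\section{Introduction}

Many fast graph algorithms spend most of their time solving linear systems in symmetric diagonally dominant (SDD) matrices\footnote{That is, symmetric matrices with $A_{uu}\ge\sum_{v\ne u}|A_{uv}|$ in every row. Graph Laplacians are the main example.}. Spielman and Teng \cite{ST04} solved these systems in nearly-linear time, and Peng and Spielman \cite{PS14} solved them in nearly-linear work and polylogarithmic depth. Both solvers rest on spectral sparsification.

Koutis \cite{Koutis14} showed that sparsification needs only spanners and uniform sampling. This gave the first distributed spectral sparsifier, and a more efficient version of the Peng--Spielman solver. The solver itself, however, did not become distributed. At each of its levels it joins vertices that were two steps apart, and the cost of simulating the new edges in the original network multiplies from level to level.

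This leaves a basic question. How many communication rounds does a network need in order to solve an SDD system supported on its own edges? We answer it up to polylogarithmic factors.

\textbf{Background on distributed solvers.} Parallel solvers and sparsifiers have since become faster and simpler \cite{KLPSS16,SZ23,BZ26}. The first nontrivial solver for general networks in the CONGEST model is due to Forster, Goranci, Liu, Peng, Sun and Ye \cite{FGLPSY21}. On a network with $n$ vertices and hop diameter $D$ it takes $n^{o(1)}(\sqrt n+D)\log(1/\epsilon)$ rounds. They also proved a worst-case lower bound\footnote{Here $\Ot(\cdot)$ and $\tilde\Omega(\cdot)$ hide factors polylogarithmic in $n$.} of $\tilde\Omega(\sqrt n+D)$, which holds already for $\epsilon=1/2$. To keep congestion under control they represent Schur complements by \emph{minors} of the input, building on work of Li and Schild \cite{LS18}.

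Anagnostides, Lenzen, Haeupler, Zuzic and Gouleakis \cite{ALHZG22} refined both bounds in terms of the shortcut quality $\mathrm{SQ}$ of the network \cite{GH16,HWZ21}, a parameter between $\Omega(D)$ and $O(\sqrt n+D)$. They proved that every network needs $\tilde\Omega(\mathrm{SQ})$ rounds. Their solver takes $n^{o(1)}\,\mathrm{SQ}\log(1/\epsilon)$ rounds when the topology is known, and $n^{o(1)}D\log(1/\epsilon)$ rounds on minor-free networks.

In all these bounds the factor $n^{o(1)}$ exceeds every power of $\log n$. Behind it lies a circularity. To compute a good minor one must solve linear systems in a sequence of intermediate minors, and these systems are solved recursively. For approximate shortest paths a similar overhead was removed by Rozho\v{n} et al.\ \cite{RGHZL22}. To our knowledge, no such result was known for linear systems, even on planar networks.

\textbf{In this work.} We show that an SDD system with polynomially bounded integer entries can be solved in $\Ot(\log(1/\epsilon))$ \emph{aggregation rounds} (Theorem~\ref{th:main}). In one such round, neighbors exchange a number, and each part of a partition into connected parts adds up one number per vertex. In the CONGEST model the number of rounds is therefore $\log(1/\epsilon)$ times
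\begin{itemize}
\item $\Ot(\sqrt n+D)$ on every network,
\item $\Ot(D)$ on networks that exclude a fixed minor,
\item $\Ot(\mathrm{SQ})$ on every network whose topology is known.
\end{itemize}
These match the lower bounds above. Conversely, $\Ot(1)$ solves simulate an aggregation round (Theorem~\ref{th:converse}). So the two problems are equivalent on each individual network, whether or not its topology is known.

The algorithm builds a chain $G_0,G_1,\ldots,G_d$ of polylogarithmic length. Each graph is a slightly smaller reweighted minor of the previous one, so no congestion accumulates. Consecutive graphs $G_i$ and $G_{i+1}$ have almost the same Schur complement on a set $C_i$ of terminals. We arrange that \emph{both} graphs are easy to solve once $C_i$ is grounded. Then one solve in either graph yields a solve in the other.

Going from fine to coarse, this gives a multigrid V-cycle for $G_0$. Going from coarse to fine, it reduces a solve in the last graph constructed so far to a \emph{single} solve in $G_0$. Hence the whole chain can be built from a crude solver for $G_0$, and the finished chain no longer uses that solver. This breaks the circularity. A chain for $A+2\lambda I$ is a crude solver for $A+\lambda I$, so we can halve $\lambda$ repeatedly, and the costs of the stages add instead of multiplying.

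Several ingredients are borrowed. Chains of approximate Schur complements are from \cite{KLPSS16}. Random contractions and deletions that preserve the inverse in expectation are from \cite{LS18}; see also \cite{BG19}. They were first performed in parallel batches in \cite{FGLPSY21}, using the localization theorem of \cite{SRS18}. Our coarsening step is a variant of one such batch. Its analysis avoids localization by an argument in the spirit of random paving \cite{Tropp08}. The sequence $A+\lambda I$ was used for row sampling in \cite{LMP13,KLMMS14}, and improving a hierarchy with the help of the current solver is the heuristic behind bootstrap multigrid \cite{BBKL11}. What is new is the reversible chain and its use to remove the recursion.

\section{Background}

\textbf{Graphs and SDD matrices.} Our graphs are signed and may have parallel edges. In a graph $G=(V,E,w>0)$, each edge $e$ has a vector $a_e\in\mathbb R^V$. The edge is either a \emph{link}, with $a_e=\pm\one_u\pm\one_v$ and $u\ne v$, or a \emph{half-edge}, with $a_e=\pm\one_u$. Let $B$ be the matrix with rows $\sqrt{w_e}\,a_e^T$, and put
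$$
L_G=B^TB=\sum_{e\in E} w_ea_ea_e^T .
$$
Every SDD matrix has this form: use one link for each pair of nonzero off-diagonal entries, and half-edges for the excess on the diagonal. We call $G$ \emph{definite} if $L_G$ is positive definite.

\begin{lemma}\label{lem:eig}
If $G$ has at most $n$ vertices and its least weight is $w_{\min}$, then every nonzero eigenvalue of $L_G$ is at least $w_{\min}/n^2$.
\end{lemma}
\begin{proof}
We may assume that the links form a connected graph. Fix a spanning tree, and change the signs of coordinates so that every tree link has the form $\one_u-\one_v$. Any two entries of a vector $x$ then differ by at most $\Delta=\sum|a_e^Tx|$, where the sum is over the tree. If some edge $h$ is a half-edge or has the form $\pm(\one_u+\one_v)$, then $\|x\|_\infty\le\Delta+|a_h^Tx|$. Otherwise the constant vectors form the kernel, and $\|x\|_\infty\le\Delta$ for $x$ orthogonal to them. In both cases Cauchy--Schwarz gives $\|x\|^2\le n^2x^TL_Gx/w_{\min}$.
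\end{proof}

\textbf{Spectral approximation.} For positive semi-definite matrices we write $X\approx_\alpha Y$ if $\exp(-\alpha)Y\preceq X\preceq\exp(\alpha)Y$. This relation survives inversion, the map $X\mapsto MXM^T$, and the addition of one positive semi-definite matrix to both sides. When approximations are composed, their parameters add. We write $\|x\|_A=\sqrt{x^TAx}$, and $\|M\|$ for the spectral norm.

\textbf{Schur complements.} Let $G$ be definite, $L=L_G$, $C\subseteq V$ and $F=V\setminus C$. We use three matrices.
\begin{itemize}
\item The \emph{grounded inverse} $N=N(G,C)$ is $(L_{FF})^{-1}$, padded with zeros to size $V\times V$.
\item The \emph{harmonic extension} $P=P(G,C)$ consists of the columns of $I-NL$ indexed by $C$.
\item The \emph{Schur complement} is $S=S(G,C)=P^TLP$.
\end{itemize}
We have $(Py)_C=y$. If $h_C=0$, then $h^TLP=0$ and $h^TLN=h^T$. Hence $y^TSy$ is the minimum of $x^TLx$ subject to $x_C=y$. Block elimination gives
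\begin{equation}\label{eq:block}
S^{-1}=(L^{-1})_{CC},\qquad L^{-1}=N+P\,(L^{-1})_{CC}\,P^T .
\end{equation}
We allow $C$ or $F$ to be empty.

\textbf{Contraction.} Let $K\subseteq E$ be a set of edges with linearly independent vectors. To contract $K$ is to impose $a_e^Tx=0$ for all $e\in K$. Consider a component, with $s$ vertices, of the graph on $V$ formed by the links of $K$. By independence it contains either $s-1$ or $s$ edges of $K$. In the first case the equations say that on this component $x$ is a multiple of a fixed $\pm1$ vector. In the second case they force $x$ to vanish there.

So the solutions form the range of a matrix $J$, which has one signed indicator column for each component of the first kind. These components are the vertices of the graph $G/K$, in which edge $e$ has the vector $J^Ta_e$. If this vector is zero we discard the edge. If it is $\pm2\cdot\one_u$, we regard the edge as a half-edge of weight $4w_e$. Thus $L_{G/K}=J^TL_GJ$.

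\textbf{The distributed model.} The \emph{network} is a connected simple graph with $n$ vertices, hop diameter $D$, and distinct $O(\log n)$-bit identifiers. In a round of the CONGEST model, $O(\log n)$ bits can cross each network edge.

We describe our algorithms at a higher level. Each vertex and each edge of the network is a processor with private randomness. A \emph{word} is a number with $\Ot(1)$ bits. An \emph{aggregation round} has three steps.
\begin{enumerate}
\item Each edge declares itself active or inactive. The components formed by the active edges are the \emph{parts}.
\item Each vertex supplies a word and learns the sum of the words in its part.
\item Each vertex shows a word to its edges. Each edge then sends a word to each endpoint, and each vertex learns the sum of the words sent to it.
\end{enumerate}
This is the Minor-Aggregation model of \cite{ZGYHS22}, restricted to sums. A broadcast within a part is a sum, and a maximum can be found bit by bit in $\Ot(1)$ rounds. Unless we name the CONGEST model, a `round' is an aggregation round. The following simulation rests on \cite{GH16,GH21,HWZ21}; see \cite{ZGYHS22,GZ22} for this formulation.

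\begin{theorem}\label{th:sim}
With high probability, an aggregation round can be simulated in the CONGEST model in $\Ot(\sqrt n+D)$ rounds on any network, in $\Ot(D)$ rounds if the network excludes a fixed minor, and in $\Ot(\mathrm{SQ})$ rounds if the topology is known to the vertices in advance.
\end{theorem}

All the graphs that we construct are of the following kind.

\begin{definition}
A graph is a \emph{network minor} if its vertices are disjoint sets of network vertices, each connected by designated network edges, and its edges are stored as follows. Each link is stored at its own network edge, which joins the two sets concerned. Each half-edge is stored at a network vertex or edge that touches its set. No processor stores more than $O(1)$ edges.
\end{definition}

A round on a network minor, with its vertices and edges as the processors, costs $O(1)$ rounds on the network: activate the designated edges, together with the active links when required. Deleting, reweighting and contracting edges of a network minor produces another network minor. In particular, the cost of simulation does not grow when these operations are repeated.

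Fix $\ell=\lceil c\log_2 n\rceil$ for a large constant $c$. In the proofs, `with high probability' means with failure probability at most $(n\ell)^{O(1)}2^{-\ell}$, where the implied constant does not depend on $c$. The next lemma is standard.

\begin{lemma}\label{lem:forest}
On a network minor, each of the following takes $\Ot(1)$ rounds with high probability:
(a) finding a maximum-weight spanning forest $T$ of the links;
(b) rooting the trees of $T$ and computing all subtree sums of given positive vertex loads;
(c) contracting a set $K$ of edges with independent vectors, and computing $J$.
\end{lemma}
\begin{proof}
(a) Start with singleton clusters. In each phase every cluster selects its heaviest outgoing link, with ties broken by identifiers, and flips a coin. A tails cluster whose link leads to a heads cluster joins that cluster. The expected number of unfinished clusters drops by a constant factor, so $O(\ell)$ phases suffice.

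(b) Root each tree at its largest identifier, and consider the flow on $T$ in which every vertex sends its load to the root. Its directions and values give the parents and the subtree sums. Go through the phases in reverse. For a tails cluster that merged in the current phase, its selected link is the only link of $T$ leaving it whose flow is still unknown. One sum over the cluster determines that flow.

(c) Run (a) on the links of $K$, keeping a sign at every vertex. When a tails cluster merges, it flips all its signs if this is needed to satisfy the equation of its link. Finally, count the vertices and the edges of $K$ in each component.
\end{proof}

\textbf{Precision.} Our graphs have at most $n$ vertices and $O(n^2)$ edges. Each weight starts as a dyadic number between $n^{-O(1)}$ and $n^{O(1)}$. It is then multiplied $\Ot(1)$ times by a power of two between $1/2$ and $8$. So we assume throughout that the weights lie between $2^{-\Ot(1)}$ and $2^{\Ot(1)}$ and are stored exactly. By Lemma~\ref{lem:eig}, the matrices $B$, $N$ and $P$ have norm $2^{\Ot(1)}$.

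We say that a matrix can be \emph{applied in $\Ot(1)$ rounds} if, for every $q$, its product with a vector of entries at most $2^q$ can be computed within additive error $2^{-q}$ in $\mathrm{poly}(q,\log n)$ rounds. This holds for $B$, $J$ and their transposes. Suppose a linear map is evaluated by a sequence of $\Ot(1)$ additions and products with matrices of norm $2^{\Ot(1)}$. An error in one step is then magnified by at most $2^{\Ot(1)}$, a bound that does not depend on $q$. So it suffices to increase $q$ by $\Ot(1)$ in each step. Accordingly, all matrices in the analysis are exact. Computed values enter only through estimates with stated tolerances, for which $q=\Ot(1)$ is enough.

\section{Distributed Coarsening}

We use the following parameters. Each of them, or its reciprocal, is an integer of size $\Ot(1)$.
\begin{equation}\label{eq:par}
\eta=\frac1{40000\,\ell},\qquad p=\frac{\eta^2}{4\ell^3},\qquad \sigma=\frac{\eta^2p}{\ell},\qquad k=\frac{2048}{\sigma},\qquad d=\frac{11\ell}{p}.
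\end{equation}

\subsection{Distributed Terminal Set Construction}

We first find a small set of terminals whose grounding makes the system easy. The construction combines Vaidya's use of maximum spanning trees as preconditioners with the critical vertices of \cite{GMT88}.

\begin{lemma}\label{lem:term}
Let $G$ be a definite network minor with $m$ edges. In $\Ot(1)$ rounds we can find, with high probability, a set $C$ of at most $4m/k$ vertices such that $N(G,C)$ can be applied in $\Ot(1)$ rounds.
\end{lemma}
\begin{proof}
Let the load of a vertex be the number of edges incident to it. The loads are positive because $G$ is definite, and they sum to at most $2m$. Let $T$ be a rooted maximum-weight spanning forest, let $s(v)$ be the load of the subtree of $v$, and let $f(v)=\lfloor s(v)/k\rfloor$. Put $v$ in $C$ if $f(v)\ge1$ and $f(v)>f(u)$ for every child $u$ of $v$.

We claim that a subtree whose root $v$ has $f(v)\ge1$ contains at most $2f(v)-1$ vertices of $C$. The values of $f$ at the children sum to at most $f(v)$. If $v\notin C$, exactly one child has a positive value, and the claim follows by induction. If $v\in C$, the count is at most $1$, $1+(2f(v)-3)$ or $1+(2f(v)-2)$, according as zero, one or several children have positive values. This proves the claim, and so $|C|\le4m/k$.

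Call the components of $T-C$ \emph{blocks}. Each block has load less than $k$. To see this, let $v$ be its top vertex. If $f(v)=0$ we are done. Otherwise descend from $v$ through children with the same value of $f$, until reaching some $u\in C$. The block avoids the subtree of $u$, so its load is at most $s(v)-s(u)<k$.

Let $F=V\setminus C$, and let $M$ be the block-diagonal part of $L_{FF}$. We show that
\begin{equation}\label{eq:jacobi}
\frac1{k^2+1}M\preceq L_{FF}\preceq 2M.
\end{equation}
Take $x$ with $x_C=0$. The two quadratic forms differ only in the links $e=uv$ that join different blocks. Such a link contributes $w_e(x_u\pm x_v)^2$ to $L_{FF}$ and $w_e(x_u^2+x_v^2)$ to $M$. This gives the upper bound.

For the lower bound, note that the path in $T$ from $u$ to $v$ meets $C$, and all its links have weight at least $w_e$. Its segment from $u$ to the first vertex of $C$ has at most $k$ links, all incident to the block $Q$ of $u$. By Cauchy--Schwarz,
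$$
w_ex_u^2\le k\sum_{g\in T,\ g\text{ incident to }Q}w_g(a_g^Tx)^2 .
$$
Fewer than $k$ links leave $Q$, and each link of $T$ is incident to at most one block. Summing over all endpoints of links between blocks proves (\ref{eq:jacobi}).

Each block can tell all its vertices about its fewer than $k$ incident edges, one edge at a time. So $M^{-1}$ can be applied with $k$ broadcasts and local arithmetic. By (\ref{eq:jacobi}), the iteration $x\leftarrow x+(2M)^{-1}(r_F-L_{FF}x)$ reduces the error in the $L_{FF}$-norm by a factor $1-1/(2k^2+2)$. This norm is within $2^{\Ot(1)}$ of the Euclidean norm, and rounding errors accumulate only additively in it. Hence $\mathrm{poly}(q,\log n)$ rounds give error $2^{-q}$.
\end{proof}

Whenever $N$ can be applied in $\Ot(1)$ rounds, the same holds for $P$ and $P^T$.

\subsection{Sampling for Distributed Coarsening}

Fix a definite graph $G$ and a set $C$, with matrices $L,B,N,P,S$. Define
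$$
\Pi=BNB^T,\qquad U=BPS^{-1/2}.
$$
Then $\Pi$ is an orthogonal projection and $U^TU=I$. Let $\pi_e=\Pi_{ee}$, and let $u_e^T$ be row $e$ of $U$. The number $\|u_e\|^2$ measures the influence of $e$ on the Schur complement. Most edges have little influence, because
\begin{equation}\label{eq:trace}
\sum_e\|u_e\|^2=|C|.
\end{equation}

We will modify a set $Z$ of edges. We encode the modification of $e\in Z$ by a number $\theta_e$:
$$
\theta_e=0\ \text{(contract)},\qquad \theta_e=-2\ \text{(halve $w_e$)},\qquad \theta_e=-1\ \text{(delete)},\qquad \theta_e=1\ \text{(double $w_e$)}.
$$
In the last three cases $w_e$ is multiplied by $1+1/\theta_e$. Let $K$ be the set of contracted edges, and let $H$ be the resulting graph. Put $\Theta=\mathrm{diag}(\theta_e)_{e\in Z}$ and $\Gamma=\Theta+\Pi_{ZZ}$. We write $B_Z$ and $U_Z$ for the submatrices formed by the rows in $Z$. The next lemma is a form of the Woodbury identity.

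\begin{lemma}\label{lem:wood}
Suppose that $\Gamma$ is invertible and $\|U_Z^T\Gamma^{-1}U_Z\|<1$. Then the vectors of $K$ are independent, the vertices of $C$ survive as distinct vertices of $H$, and $H$ is definite. With the signs of $J$ chosen to be positive on $C$,
\begin{align}
S(H,C)&=S^{1/2}\left(I+U_Z^T\Gamma^{-1}U_Z\right)S^{1/2},\label{eq:woodS}\\
J\,N(H,C)\,J^T&=N-NB_Z^T\Gamma^{-1}B_ZN.\label{eq:woodN}
\end{align}
\end{lemma}
\begin{proof}
If $t\in\mathbb R^Z$ is supported on $K$ and $B_Z^Tt=0$, then $\Gamma t=0$, so $t=0$. Thus the vectors of $K$ are independent. Identify vectors on $H$ with their images under $J$. The bilinear form of $L_H$ then becomes
$$
\mathcal E(h,x)=h^TLx+\sum_{e\in Z\setminus K}\theta_e^{-1}(Bh)_e(Bx)_e,\qquad h,x\in\mathrm{range}(J).
$$
It is positive semi-definite, since no new weight is negative. Given $y\in\mathbb R^C$ and $r\in\mathbb R^V$, set
$$
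x_0=Py+Nr,\qquad t=\Gamma^{-1}B_Zx_0,\qquad x=x_0-NB_Z^Tt .
$$
Then $x_C=y$ and $B_Zx=\Gamma t-\Pi_{ZZ}t=\Theta t$. In particular $Bx$ vanishes on $K$, so $x\in\mathrm{range}(J)$. Since $y$ is arbitrary, the vertices of $C$ lie in distinct columns of $J$. For $h\in\mathrm{range}(J)$ with $h_C=0$ we get
\begin{equation}\label{eq:stat}
\mathcal E(h,x)=h^T(r-B_Z^Tt)+t^TB_Zh=h^Tr .
\end{equation}

Take $r=0$. By (\ref{eq:stat}), $x$ has the least energy among the vectors of $\mathrm{range}(J)$ that equal $y$ on $C$. This energy is
$$
\mathcal E(x,x)=y^TSy+t^T\Pi_{ZZ}t+t^T\Theta t=y^TS^{1/2}\left(I+U_Z^T\Gamma^{-1}U_Z\right)S^{1/2}y ,
$$
which is positive for $y\ne0$.

Now suppose that $h\in\mathrm{range}(J)$ has zero energy. Then $h_C=0$, so $z=Bh$ satisfies $\Pi z=z$. Also $z$ is supported on the deleted edges, where $\theta_e=-1$. Hence $\Gamma z_Z=\Theta z_Z+z_Z=0$, which gives $z=0$ and $h=0$. So $H$ is definite, and (\ref{eq:woodS}) follows.

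Finally take $y=0$. Then (\ref{eq:stat}) says that $x=JN(H,C)J^Tr$, which is (\ref{eq:woodN}).
\end{proof}

If $\Pi_{ZZ}$ were diagonal, the change in (\ref{eq:woodS}) would be $\sum_{e\in Z}u_eu_e^T/(\theta_e+\pi_e)$. Algorithm~\ref{alg:coarsen} selects edges of small influence for which $\Pi_{ZZ}$ is nearly diagonal. It then draws the $\theta_e$ so that this sum is nearly unbiased. The approximate inverse $X$ is used only to recognize the edges of small influence.

\begin{algorithm}[ht]
\underline{Input:} Definite network minor $G$, and a routine that applies a matrix $X\approx_1L_G^{-1}$

\underline{Output:} Graph $H$ and terminal set $C$
\vspace{0.2cm}
\begin{algorithmic}[1]
\STATE Compute $C$ by Lemma~\ref{lem:term}
\STATE For each edge $e$ compute $\hat\pi_e\in[0,1]$ within $p/4$ of $\pi_e$
\STATE For each edge $e$ compute $\hat\nu_e$ within $\sigma/32$ of $\nu_e$, the squared norm of row $e$ of $BPX_{CC}P^TB^T$
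\STATE Put each edge in a set $Y$ independently with probability $p$
\STATE For each $e\in Y$ compute $\hat\rho_e$ within $p$ of $\rho_e=\sum_{f\in Y\setminus\{e\}}\Pi_{ef}^2$
\STATE Let $Z:=\{e\in Y:\ \hat\nu_e\le\sigma/16\text{ and }\hat\rho_e\le2p\}$
\STATE Independently for each $e\in Z$:\\
\quad if $\hat\pi_e\ge1/2$, contract $e$ with probability $\hat\pi_e/2$, and otherwise halve its weight\\
\quad if $\hat\pi_e<1/2$, delete $e$ with probability $(1-\hat\pi_e)/2$, and otherwise double its weight
\STATE Return the resulting graph $H$, and $C$
\end{algorithmic}
\caption{\textsc{Coarsen}}\label{alg:coarsen}
\end{algorithm}

The analysis uses the matrix Chernoff and Hoeffding inequalities of Tropp \cite{Tropp12}, in the following form.

\begin{theorem}\label{th:tropp}
Let $Q_1,Q_2,\ldots$ be finitely many independent random symmetric $s\times s$ matrices.
\begin{itemize}
\item[(a)] If $0\preceq Q_i\preceq RI$ and $\|\sum_i\mathbb E\,Q_i\|\le\mu$, then $\|\sum_iQ_i\|\le6\mu+\ell R$, except with probability $s2^{-\ell}$.
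\item[(b)] If $\mathbb E\,Q_i=0$ and $Q_i^2\preceq A_i^2$ for fixed symmetric matrices with $\|\sum_iA_i^2\|\le v$, then $\|\sum_iQ_i\|\le\sqrt{8v\ell}$, except with probability $2s\exp(-\ell)$.
\end{itemize}
\end{theorem}

As in \cite{SS08}, the estimates come from the Johnson--Lindenstrauss lemma with random signs \cite{Ach03}.

\begin{theorem}\label{th:jl}
Let $M$ be a matrix with $s$ rows and let $0<\alpha<1$. Let $g_1,\ldots,g_t$ be independent uniform $\pm1$ vectors, for a suitable $t=O(\ell/\alpha^2)$. Except with probability $s2^{-\ell}$, for every $e$ the average of the numbers $(Mg_j)_e^2$ is within a factor $1\pm\alpha$ of the squared norm of row $e$ of $M$.
\end{theorem}

We first show that the test on $\rho_e$ leaves a nearly diagonal matrix.

\begin{lemma}\label{lem:diag}
Let $Y'=\{e\in Y:\rho_e\le3p\}$. With high probability, the off-diagonal part of $\Pi_{Y'Y'}$ has norm at most $\eta$.
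\end{lemma}
\begin{proof}
Fix disjoint sets $E_0,E_1\subseteq E$, and condition on $Y\cap E_0$. For $f\in E_1$ let $g_f$ be column $f$ of $\Pi$, restricted to the rows in $Y\cap E_0$. Since $\Pi$ is a projection, $\sum_fg_fg_f^T\preceq I$. Apply Theorem~\ref{th:tropp}(a) to the matrices $\one[f\in Y]\,g_fg_f^T$, over those $f\in E_1$ with $\|g_f\|^2\le3p$. With high probability their sum has norm at most $6p+3p\ell\le4p\ell$. Every $f\in Y'\cap E_1$ occurs in this sum, because $\|g_f\|^2\le\rho_f$. Therefore
\begin{equation}\label{eq:bip}
\|\Pi_{Y'\cap E_0,\;Y'\cap E_1}\|\le2\sqrt{p\ell}.
\end{equation}

Label the edges by distinct $\ell$-bit strings. For each proper prefix of a label, let $E_0$ and $E_1$ be the sets of edges whose labels continue this prefix with $0$ and with $1$. With high probability (\ref{eq:bip}) holds for all these pairs.

Split the off-diagonal part of $\Pi_{Y'Y'}$ into $\ell$ matrices, according to the first position at which the row and column labels differ. Each of them is block-diagonal, with one block per prefix. The norm of a block is the left side of (\ref{eq:bip}). So the total norm is at most $2\ell\sqrt{p\ell}=\eta$.
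\end{proof}

\begin{theorem}\label{th:coarsen}
\textsc{Coarsen} uses $\Ot(1)$ rounds and $\Ot(1)$ applications of $X$. There is an event $\mathcal S$ of high probability on which the following hold.
\begin{itemize}
\item[(a)] $H$ is a definite network minor that contains $C$, and $(L_H^{-1})_{CC}\approx_{1/(10d)}(L_G^{-1})_{CC}$.
\item[(b)] Both $N(G,C)$ and $N(H,C)$ can be applied in $\Ot(1)$ rounds, without using $X$.
\end{itemize}
Moreover, if $G$ has $m$ edges and $H$ has $m'$ edges, then $\mathbb E[m'\one_{\mathcal S}]\le(1-3p/32)\,m$.
\end{theorem}
\begin{proof}
\emph{The estimates.} Row $e$ of $\Pi$ has squared norm $\pi_e$. For $e\in Y$, row $e$ of $\Pi\,\mathrm{diag}(\one_Y)$ has squared norm $\pi_e^2+\rho_e$. Estimating this within $p/4$ and subtracting $\hat\pi_e^2$ gives $\rho_e$ within $p$. The matrix of Step~3 equals $URU^T$, where $R=S^{1/2}X_{CC}S^{1/2}\approx_1I$ by (\ref{eq:block}). So $\nu_e=\|Ru_e\|^2$, and
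\begin{equation}\label{eq:nu}
\|u_e\|^2/8\le\nu_e\le8\|u_e\|^2 .
\end{equation}
All three matrices have norm at most $3$. By Theorem~\ref{th:jl}, $\Ot(1)$ applications of each give the required estimates with high probability. Together with Lemmas~\ref{lem:forest} and~\ref{lem:term}, this proves the bound on the cost.

Let $\mathcal S$ be the event that these subroutines succeed and that the three high-probability bounds used below hold. When the estimates are accurate, every $e\in Z$ has $\rho_e\le3p$ and $\nu_e\le3\sigma/32$. By (\ref{eq:nu}) it also has $\|u_e\|^2\le\sigma$.

\emph{Proof of (a).} Apply Theorem~\ref{th:tropp}(a) to the matrices $\one[e\in Y]\,u_eu_e^T$, over the edges with $\|u_e\|^2\le\sigma$. With high probability,
$$
\|U_Z\|^2\le6p+\ell\sigma\le7p .
$$
Let $\Lambda=\mathrm{diag}(\theta_e+\hat\pi_e)_{e\in Z}$. All four outcomes of Step~7 have $|\theta_e+\hat\pi_e|\ge1/2$, so $\|\Lambda^{-1}\|\le2$. Lemma~\ref{lem:diag} gives $\|\Gamma-\Lambda\|\le\eta+p/4\le2\eta$. Hence $\Gamma$ is invertible, and
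\begin{equation}\label{eq:neumann}
\|I-\Lambda^{-1}\Gamma\|\le4\eta\le\tfrac12,\qquad\|\Gamma^{-1}\|\le4,\qquad\|\Gamma^{-1}-\Lambda^{-1}\|\le16\eta .
\end{equation}

Condition on everything before Step~7. The variables $\xi_e=1/(\theta_e+\hat\pi_e)$ are independent, and $|\xi_e|\le2$. They have mean zero, because in the two cases of Step~7
$$
\frac{\hat\pi_e/2}{\hat\pi_e}+\frac{1-\hat\pi_e/2}{\hat\pi_e-2}=0,\qquad\qquad
\frac{(1-\hat\pi_e)/2}{\hat\pi_e-1}+\frac{(1+\hat\pi_e)/2}{\hat\pi_e+1}=0 .
$$
Apply Theorem~\ref{th:tropp}(b) with $A_e=2u_eu_e^T$. We may take $v=28\sigma p\ge4\sigma\|U_Z\|^2$. So with high probability
$$
\|U_Z^T\Lambda^{-1}U_Z\|=\Big\|\sum_{e\in Z}\xi_eu_eu_e^T\Big\|\le\sqrt{224\,\sigma p\ell}\le15\eta p .
$$
Consequently $\|U_Z^T\Gamma^{-1}U_Z\|\le15\eta p+16\eta\cdot7p=127\eta p$. Lemma~\ref{lem:wood} now applies, and gives $S(H,C)\approx_{254\eta p}S$. By (\ref{eq:par}) we have $254\eta p\le1/(10d)$. Inverting both sides proves (a).

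\emph{Proof of (b).} For $N=N(G,C)$ this is Lemma~\ref{lem:term}. Hence $\Gamma=\Theta+B_ZNB_Z^T$ can be applied in $\Ot(1)$ rounds. By (\ref{eq:neumann}), the iteration $t\leftarrow t+\Lambda^{-1}(z-\Gamma t)$ at least halves the error in each step, so $\Gamma^{-1}$ can be applied in $\Ot(1)$ rounds as well. By (\ref{eq:woodN}), the same holds for $JN(H,C)J^T$. Obtain $J_0$ from $J$ by keeping one nonzero entry in each column. Then $J_0^TJ=I$, and $N(H,C)=J_0^T\big(JN(H,C)J^T\big)J_0$.

\emph{The number of edges.} By (\ref{eq:trace}), at most $256|C|/\sigma\le m/2$ edges have $\|u_e\|^2>\sigma/256$. For the analysis, let every edge draw an independent uniform number $c_e\in[0,1]$. Let Step~7 contract or delete $e$ when $c_e$ is at most the stated probability, which is always at least $1/4$.

Call $e$ \emph{lucky} if $\|u_e\|^2\le\sigma/256$, $e\in Y$, $\rho_e\le p$ and $c_e\le1/4$. On $\mathcal S$, every lucky edge passes both tests of Step~6 and is removed. Also
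$$
\mathbb E[\rho_e\mid e\in Y]=p(\pi_e-\pi_e^2)\le p/4,
$$
so $\rho_e\le p$ with conditional probability at least $3/4$. The expected number of lucky edges is thus at least $\frac m2\cdot p\cdot\frac34\cdot\frac14=3pm/32$. Since $m'\one_{\mathcal S}$ is at most $m$ minus the number of lucky edges, the last claim follows.
\end{proof}

\subsection{The Algorithm}

Repeated coarsening produces graphs $G_0,G_1,\ldots$ and sets $C_i$, where $C_i$ belongs to both $G_i$ and $G_{i+1}$. We write $L_i=L_{G_i}$ and
$$
N_i=N(G_i,C_i),\quad P_i=P(G_i,C_i),\qquad N_i'=N(G_{i+1},C_i),\quad P_i'=P(G_{i+1},C_i).
$$
Each call to \textsc{Coarsen} needs an approximate inverse of its input. Algorithm~\ref{alg:chain} obtains it by running the existing levels backwards. The matrices $X_i$ and $W_i$ are never formed; their formulas describe how to apply them.

\begin{algorithm}[ht]
\underline{Input:} Definite network minor $G_0$, and a routine that applies a matrix $X_0\approx_{0.9}L_0^{-1}$

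\underline{Output:} A routine that applies a matrix $W_0$
\vspace{0.2cm}
\begin{algorithmic}[1]
\FOR{$i=0,\ldots,d-1$}
\STATE $(G_{i+1},C_i):=\textsc{Coarsen}(G_i,X_i)$
\STATE Define $X_{i+1}:=N_i'+P_i'\,(X_i)_{C_iC_i}\,(P_i')^T$
\ENDFOR
\STATE Let $W_d$ be the empty matrix
\STATE For $i=d-1,\ldots,0$ define $W_i:=N_i+P_i\,(W_{i+1})_{C_iC_i}\,P_i^T$
\STATE Return $W_0$
\end{algorithmic}
\caption{\textsc{BuildChain}}\label{alg:chain}
\end{algorithm}

\begin{theorem}\label{th:chain}
\textsc{BuildChain} uses $\Ot(1)$ rounds and $\Ot(1)$ applications of $X_0$. With high probability $W_0\approx_{0.1}L_0^{-1}$, and $W_0$ can be applied in $\Ot(1)$ rounds without using $X_0$.
\end{theorem}
\begin{proof}
We show by induction that $X_i\approx_{0.9+i/(10d)}L_i^{-1}$, as long as the calls to \textsc{Coarsen} succeed. In particular, every call receives a valid input. Suppose that the claim holds for $i$. By Theorem~\ref{th:coarsen}(a),
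$$
(X_i)_{C_iC_i}\approx_{0.9+(i+1)/(10d)}(L_{i+1}^{-1})_{C_iC_i}.
$$
Identity (\ref{eq:block}) for the pair $(G_{i+1},C_i)$ gives the claim for $i+1$. Each call uses fresh randomness, so with high probability all $d$ calls succeed.

Count the edges of $G_d$ as zero if some call fails. By Theorem~\ref{th:coarsen}, the expectation of this count is at most $O(n^2)(1-3p/32)^d\le O(n^2)2^{-\ell}$. So with high probability $G_d$ has no edges. Being definite, it then has no vertices, and $W_d=L_d^{-1}$. Now use Theorem~\ref{th:coarsen}(a) together with identity (\ref{eq:block}) for the pair $(G_i,C_i)$. Downward induction gives $W_i\approx_{(d-i)/(10d)}L_i^{-1}$.

It remains to count rounds. By Theorem~\ref{th:coarsen}(b), the matrices $N_i,N_i',P_i,P_i'$ and their transposes can be applied in $\Ot(1)$ rounds. These routines run on the network minors $G_i$ and $G_{i+1}$ and call no other level, so one bound holds for all $i$. Moving the entries indexed by $C_i$ between the two graphs takes one broadcast.

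An application of $X_{i+1}$ makes exactly one call to $X_i$. So it consists of $O(d)$ such operations and a single application of $X_0$. Likewise, an application of $W_0$ consists of $O(d)$ such operations and nothing else. Finally, there are $d$ calls to \textsc{Coarsen}, and each applies its matrix $X_i$ only $\Ot(1)$ times.
\end{proof}

\section{Nearly optimal distributed SDD solver}

\textbf{The problem.} An \emph{instance} consists of an $n\times n$ SDD matrix $A$ and a vector $b$ in its range. Their entries are integers of magnitude $n^{O(1)}$, and $A_{uv}=0$ unless $u=v$ or $uv$ is a network edge. Vertex $u$ knows $b_u$ and row $u$ of $A$. Given $0<\epsilon\le1/2$, it must output $x_u$, where
\begin{equation}\label{eq:goal}
\|x-A^+b\|_A\le\epsilon\,\|A^+b\|_A .
\end{equation}

\textbf{The solver.} Theorem~\ref{th:chain} turns any approximate inverse into a more accurate one, whose cost does not depend on the cost of the first. Algorithm~\ref{alg:solve} spends the gain in accuracy on halving a diagonal shift. It ends with iterative refinement, scaled so that all messages stay short.

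\begin{algorithm}[ht]
\underline{Input:} Instance $(A,b)$, parameter $\epsilon$

\underline{Output:} Vector $x$
\vspace{0.2cm}
\begin{algorithmic}[1]
\STATE Let $\lambda_0$ be the least power of two that is at least $\max(1,\,2\max_uA_{uu})$
\STATE Set $\lambda:=\lambda_0$ and $W:=I/\lambda_0$
\WHILE{$\lambda>1/(10n^2)$}
\STATE Set $\lambda:=\lambda/2$, and let $G$ be the graph with $L_G=A+\lambda I$
\STATE Set $W:=\textsc{BuildChain}(G,W)$, and discard the previous chain
\ENDWHILE
\STATE Set $r_0:=b$, and choose $t=O(\log(n/\epsilon))$ sufficiently large
\FOR{$j=0,\ldots,t-1$}
\STATE Compute an integer vector $y_j$ with $\|y_j-Wr_j\|_\infty\le1$, and set $r_{j+1}:=2(r_j-Ay_j)$
\ENDFOR
\STATE Return $x:=\sum_{j<t}2^{-j}y_j$
\end{algorithmic}
\caption{\textsc{DistributedSolve}}\label{alg:solve}
\end{algorithm}

\begin{theorem}\label{th:main}
\textsc{DistributedSolve} takes $\Ot(\log(1/\epsilon))$ aggregation rounds. With high probability its output satisfies (\ref{eq:goal}).
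\end{theorem}
\begin{proof}
Each graph $G$ in Step~4 is a definite network minor with singleton vertices. Since $\|A\|\le\lambda_0$, we have $I/\lambda_0\approx_{\ln2}(A+\frac{\lambda_0}2I)^{-1}$. So the first call to \textsc{BuildChain} has a valid input. In every later call
$$
W\approx_{0.1}(A+2\lambda I)^{-1}\approx_{\ln2}(A+\lambda I)^{-1},
$$
and $0.1+\ln2<0.9$. By Theorem~\ref{th:chain}, each $W$ can be applied in $\Ot(1)$ rounds, with a bound that does not depend on the earlier chains. There are $O(\log n)$ calls. So the first loop takes $\Ot(1)$ rounds and succeeds with high probability.

After this loop, $W\approx_{0.1}(A+\lambda I)^{-1}$ with $1/(20n^2)<\lambda\le1/(10n^2)$. By Lemma~\ref{lem:eig}, the nonzero eigenvalues of $A$ are at least $1/n^2$. On the range of $A$, the eigenvalues of $A^{1/2}WA^{1/2}$ therefore lie between $\exp(-0.1)/1.1>3/4$ and $\exp(0.1)<5/4$. Hence
$$
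\|A^+r-Wr\|_A\le\tfrac14\|r\|_{A^+}\qquad\text{for all }r\in\mathrm{range}(A).
$$
Each $r_j$ is an integer vector in the range of $A$, and it is computed exactly. We get
$$
\|r_{j+1}\|_{A^+}=2\|A^+r_j-y_j\|_A\le\tfrac12\|r_j\|_{A^+}+2\sqrt{n\lambda_0}.
$$
So $\|r_j\|_{A^+}\le\|b\|_{A^+}+4\sqrt{n\lambda_0}$ for all $j$. In particular, the entries of $r_j$ and $y_j$ have magnitude $n^{O(1)}$, and each iteration takes $\Ot(1)$ rounds.

Finally, $b-Ax=2^{-t}r_t$. If $b\ne0$, then $\|b\|_{A^+}\ge\lambda_0^{-1/2}$, because $b$ is an integer vector. Thus
$$
\|x-A^+b\|_A=2^{-t}\|r_t\|_{A^+}\le2^{-t}\big(1+4\lambda_0\sqrt n\big)\,\|A^+b\|_A\le\epsilon\,\|A^+b\|_A .
$$
If $b=0$, we take every $y_j$ to be zero.
\end{proof}

Theorem~\ref{th:sim} now gives the bounds stated in the introduction.

\begin{corollary}\label{cor:congest}
In the CONGEST model, every instance can be solved with high probability in
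$$
\Ot\big((\sqrt n+D)\log(1/\epsilon)\big)
$$
rounds. The bound improves to $\Ot(D\log(1/\epsilon))$ if the network excludes a fixed minor, and to $\Ot(\mathrm{SQ}\log(1/\epsilon))$ if its topology is known in advance.
\end{corollary}

\textbf{Optimality.} For $n^{-O(1)}\le\epsilon\le1/2$, Corollary~\ref{cor:congest} matches the lower bounds of \cite{FGLPSY21,ALHZG22} up to polylogarithmic factors. We can also show that the reduction to aggregation loses only such factors on each particular network.

\begin{theorem}\label{th:converse}
Fix a network and let $\tau\ge1$. All algorithms below succeed with high probability.
\begin{itemize}
\item[(a)] If an aggregation round can be simulated in $\tau$ CONGEST rounds, then every instance can be solved in $\Ot(\tau\log(1/\epsilon))$ CONGEST rounds.
\item[(b)] If every instance can be solved to accuracy $n^{-8}$ in $\tau$ CONGEST rounds, then an aggregation round can be simulated in $\Ot(\tau)$ CONGEST rounds.
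\end{itemize}
\end{theorem}
\begin{proof}
Part (a) follows from Theorem~\ref{th:main}. For (b), let each edge processor be simulated by one of its endpoints. Then only the sums over parts need more than an exchange between neighbors.

Let $L$ be the unweighted Laplacian of the active edges, let $A=I+n^{10}L$, and let $b$ be a $0/1$ vector. By Lemma~\ref{lem:eig}, $A^{-1}b$ is within Euclidean distance $n^{-8}\|b\|\le n^{-7}$ of the vector of averages of $b$ over the parts. Since $A\succeq I$, a solve to accuracy $n^{-8}$ finds $A^{-1}b$ within distance $n^{-7}$. Distinct fractions with denominators at most $n$ differ by at least $n^{-2}$. So each vertex learns the exact fraction of ones in its part.

With $O(\log n)$ such solves, every part finds its largest identifier, bit by bit. One more solve, on the indicator vector of these leaders, gives the sizes of the parts. Fractions then become counts, and words can be summed one bit position at a time.
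\end{proof}

\section{Concluding Remarks}

{\bf Remark 1.} Koutis \cite{Koutis14} asked whether the efficiency of multigrid extends to general SDD matrices. The matrix $W_0$ is a V-cycle with block Jacobi smoothing. Its coarse vertices are connected aggregates, so a planar input has planar coarse graphs at all levels. However, the errors of our levels still compound, and the exponents hidden in $\Ot(\cdot)$ are large. We make no claim of practicality. It would be interesting to remove a constant fraction of the edges in each step.

{\bf Remark 2.} The final chain does not depend on $b$. Once it has been built correctly, the second loop of Algorithm~\ref{alg:solve} is deterministic and works for all right-hand sides, including adaptively chosen ones. So the solver can replace the earlier ones as a subroutine, for instance in the estimation of effective resistances \cite{SS08} and in distributed flow algorithms \cite{FGLPSY21,Vos23}.

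{\bf Remark 3.} We do not show that $\Ot(\mathrm{SQ})$ rounds suffice on an arbitrary network of unknown topology. By Theorem~\ref{th:converse}, this is now exactly the question of whether sums over connected parts can be computed that fast.

{\bf Remark 4.} Our construction depends on randomness, and the balanced moves of Step~7 of \textsc{Coarsen} depend on symmetry. We leave open whether polylogarithmically many aggregation rounds suffice for a deterministic solver, or for directed Laplacians.

\begin{thebibliography}{99}

\bibitem{Ach03}
D.~Achlioptas.
\newblock Database-friendly random projections: Johnson--Lindenstrauss with binary coins.
\newblock {\em J. Comput. Syst. Sci.}, 66(4):671--687, 2003.

\bibitem{ALHZG22}
I.~Anagnostides, C.~Lenzen, B.~Haeupler, G.~Zuzic, and T.~Gouleakis.
\newblock Almost universally optimal distributed Laplacian solvers via low-congestion shortcuts.
\newblock In {\em DISC}, 2022.

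\bibitem{BZ26}
Y.~Baumann and G.~Z\"ocklein.
\newblock Parallel spectral graph sparsification via low diameter decompositions.
\newblock arXiv:2607.25059, 2026.

\bibitem{BBKL11}
A.~Brandt, J.~Brannick, K.~Kahl, and I.~Livshits.
\newblock Bootstrap AMG.
\newblock {\em SIAM J. Sci. Comput.}, 33(2):612--632, 2011.

\bibitem{BG19}
G.~Bravo-Hermsdorff and L.~M. Gunderson.
\newblock A unifying framework for spectrum-preserving graph sparsification and coarsening.
\newblock In {\em NeurIPS}, 2019.

\bibitem{FGLPSY21}
S.~Forster, G.~Goranci, Y.~P. Liu, R.~Peng, X.~Sun, and M.~Ye.
\newblock Minor sparsifiers and the distributed Laplacian paradigm.
\newblock In {\em FOCS}, 2021.

\bibitem{GMT88}
H.~Gazit, G.~L. Miller, and S.-H. Teng.
\newblock Optimal tree contraction in the EREW model.
\newblock In {\em Concurrent Computations}. Plenum Press, 1988.

\bibitem{GH16}
M.~Ghaffari and B.~Haeupler.
\newblock Distributed algorithms for planar networks II: Low-congestion shortcuts, MST, and min-cut.
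\newblock In {\em SODA}, 2016.

\bibitem{GH21}
M.~Ghaffari and B.~Haeupler.
\newblock Low-congestion shortcuts for graphs excluding dense minors.
\newblock In {\em PODC}, 2021.

\bibitem{GZ22}
M.~Ghaffari and G.~Zuzic.
\newblock Universally-optimal distributed exact min-cut.
\newblock In {\em PODC}, 2022.

\bibitem{HWZ21}
B.~Haeupler, D.~Wajc, and G.~Zuzic.
\newblock Universally-optimal distributed algorithms for known topologies.
\newblock In {\em STOC}, 2021.

\bibitem{KLMMS14}
M.~Kapralov, Y.~T. Lee, C.~Musco, C.~Musco, and A.~Sidford.
\newblock Single pass spectral sparsification in dynamic streams.
\newblock In {\em FOCS}, 2014.

\bibitem{Koutis14}
I.~Koutis.
\newblock Simple parallel and distributed algorithms for spectral graph sparsification.
\newblock In {\em SPAA}, 2014.

\bibitem{KLPSS16}
R.~Kyng, Y.~T. Lee, R.~Peng, S.~Sachdeva, and D.~A. Spielman.
\newblock Sparsified Cholesky and multigrid solvers for connection Laplacians.
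\newblock In {\em STOC}, 2016.

\bibitem{LS18}
H.~Li and A.~Schild.
\newblock Spectral subspace sparsification.
\newblock In {\em FOCS}, 2018.

\bibitem{LMP13}
M.~Li, G.~L. Miller, and R.~Peng.
\newblock Iterative row sampling.
\newblock In {\em FOCS}, 2013.

\bibitem{PS14}
R.~Peng and D.~A. Spielman.
\newblock An efficient parallel solver for SDD linear systems.
\newblock In {\em STOC}, 2014.

\bibitem{RGHZL22}
V.~Rozho\v{n}, C.~Grunau, B.~Haeupler, G.~Zuzic, and J.~Li.
\newblock Undirected $(1+\epsilon)$-shortest paths via minor-aggregates: Near-optimal deterministic parallel and distributed algorithms.
\newblock In {\em STOC}, 2022.

\bibitem{SZ23}
S.~Sachdeva and Y.~Zhao.
\newblock A simple and efficient parallel Laplacian solver.
\newblock In {\em SPAA}, 2023.

\bibitem{SRS18}
A.~Schild, S.~Rao, and N.~Srivastava.
\newblock Localization of electrical flows.
\newblock In {\em SODA}, 2018.

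\bibitem{SS08}
D.~A. Spielman and N.~Srivastava.
\newblock Graph sparsification by effective resistances.
\newblock In {\em STOC}, 2008.

\bibitem{ST04}
D.~A. Spielman and S.-H. Teng.
\newblock Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems.
\newblock In {\em STOC}, 2004.

\bibitem{Tropp08}
J.~A. Tropp.
\newblock The random paving property for uniformly bounded matrices.
\newblock {\em Studia Math.}, 185(1):67--82, 2008.

\bibitem{Tropp12}
J.~A. Tropp.
\newblock User-friendly tail bounds for sums of random matrices.
\newblock {\em Found. Comput. Math.}, 12(4):389--434, 2012.

\bibitem{Vos23}
T.~de~Vos.
\newblock Minimum cost flow in the CONGEST model.
\newblock In {\em SIROCCO}, 2023.

\bibitem{ZGYHS22}
G.~Zuzic, G.~Goranci, M.~Ye, B.~Haeupler, and X.~Sun.
\newblock Universally-optimal distributed shortest paths and transshipment via graph-based $\ell_1$-oblivious routing.
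\newblock In {\em SODA}, 2022.

\end{thebibliography}

\end{document}
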